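\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\orb}{\mathbb{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\LG}{\mathfrak{g}}
\newcommand{\LL}{\mathfrak{l}}
\newcommand{\LN}{\mathfrak{n}}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\ad}{ad}
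\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\title{Crepant Partial Resolutions of Contact Cones via Parabolic Induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A contact cone is a conic symplectic singularity whose symplectic form has weight one and whose contracting action is free away from the vertex. These are the cones over possibly singular contact Fano varieties, and the nilpotent cone is the basic example. We show that all of these Fano varieties are K\"ahler--Einstein. We use this to show that every crepant projective partial resolution of a contact cone is, up to a quasi-\'etale map and a factor which is left untouched, induced from a nilpotent orbit along a principal bundle on a flag variety. Under either of two further hypotheses, one of which is automatic for orbits of type $A$, this induction is that of Lusztig and Spaltenstein.
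\end{abstract}

\maketitle

\section{Introduction}

In \cite{BG}, Bellamy and Gannon identify the Hamiltonian Cox space of the nilpotent cone $\mathcal{N}$ and obtain from it all crepant projective partial resolutions of $\mathcal{N}$. Each of these is a bundle $G \times^P (\mathcal{N}_L \times \mathfrak{u}_P)$ over a flag variety, built from the nilpotent cone of a Levi subgroup. Crepant models of other nilpotent orbit closures have a similar shape \cite{Fu03,Na09}. In this article we ask how much of this Lie theory is forced by the symplectic geometry alone, when no group is given in advance.

We work over $\C$. A \textit{contact cone} is an affine symplectic variety $X = \Spec \bigoplus_{j \geq 0} R_j$, with $R_0 = \C$, such that the symplectic form $\omega$ has weight one and $\Gm$ acts freely on the complement of the vertex $o$. We allow $X$ to be a point. If $\dim X = 2n > 0$, then $\mathbb{P}X := \Proj \bigoplus_j R_j$ carries an ample line bundle $H = \O(1)$ with $-K_{\mathbb{P}X} = nH$. It is a singular contact variety in the sense of \cite{Sm}, and it is Fano. We call a contact cone a \textit{nilpotent cover} if it admits a finite graded Poisson map onto the closure of a nilpotent orbit in a semisimple Lie algebra.

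The singular form of the LeBrun--Salamon conjecture predicts that every contact cone is a nilpotent cover. This holds if $\O(X)$ is generated in degree one \cite{Na18}. Building on \cite{Be98}, it has recently been proved when $\mathbb{P}X$ is smooth \cite{OAI,HLW}, and the existence of a K\"ahler--Einstein metric on $\mathbb{P}X$ is then a consequence of homogeneity. Our first result produces the metric with no restriction on the singularities.

\begin{Theorem}\label{thm:KE}
Let $X$ be a contact cone of positive dimension. Then $\mathbb{P}X$ is K-polystable and carries a weak K\"ahler--Einstein metric. Moreover, the group $K(X)$ of graded Poisson automorphisms of $X$ is reductive.
\end{Theorem}

By a theorem of Odaka \cite{Od}, which completes the program of \cite{NO,XZ26}, every symplectic singularity is a hyperk\"ahler cone for \textit{some} Reeb vector. What we prove is that this Reeb vector generates the given $\Gm$-action. Freeness is essential here. The surface $xy = z^3$ with degrees $(1,2,1)$ has a form of weight one, and its group of graded Poisson automorphisms is not reductive.

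\subsection{The main result}

Let $\cP \to F$ be a principal $L$-bundle on a smooth variety, and let $W$ be an affine Hamiltonian $L$-variety. Let $\Ind(\cP, W)$ denote the Hamiltonian reduction of $T^*\cP \times W$ by $L$. This is the minimal coupling construction of Sternberg and Weinstein \cite{St,We}. For the bundle $G/U_P \to G/P$ and a nilpotent orbit $\orb$ of the Levi subgroup, it gives the variety $G \times^P (\overline{\orb} \times \mathfrak{u}_P)$ underlying Lusztig--Spaltenstein induction. We write $\widetilde{\orb}$ for the normalization of $\overline{\orb}$.

\begin{Theorem}\label{thm:main}
Let $X$ be a contact cone, let $\pi \colon Y \to X$ be a crepant projective partial resolution, and put $F := \pi^{-1}(o)_{\mathrm{red}}$. Then:
\begin{enumerate}
\item The variety $F$ is a flag variety. There are a contact cone $X'$, a connected semisimple subgroup $L \subseteq K(X')$ and a principal $L$-bundle $\cP \to F$, admitting no reduction to a smaller connected reductive subgroup, such that $Y \cong \Ind(\cP, X')$.
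\item The image of the moment map $X' \to \LL^*$ is the closure of a nilpotent orbit $\orb$, and $X_0 := X' \git L$ is a contact cone.
\item The variety $Y_1 := \Ind(\cP, \widetilde{\orb})$ is a crepant projective partial resolution of $X_1 := \Spec \O(Y_1)$. There are finite, surjective, quasi-\'etale graded Poisson maps
\[
Y \to Y_1 \times X_0 \qquad \text{and} \qquad X \to X_1 \times X_0,
\]
compatible with $\pi$.
\end{enumerate}
\end{Theorem}

Thus a crepant partial resolution can only modify a factor which is built from a flag variety and a nilpotent orbit. When $Y$ is smooth, the conclusion is that $Y \cong T^*F$ with $F$ a flag variety. That case is closely related to the classification of Mori contractions of contact manifolds in \cite{KPSW}, combined with the Campana--Peternell conjecture. We use the recent proof \cite{Li} of that conjecture in general.

\begin{Corollary}\label{cor:decomp}
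Every contact cone admits a finite, surjective, quasi-\'etale Poisson map onto a product of a $\Q$-factorial terminal contact cone and of varieties $\Spec \O(\Ind(\cP, \widetilde{\orb}))$ as in Theorem~\ref{thm:main}.
\end{Corollary}

\subsection{The homogeneity of $\cP$}

By a \textit{line} in $F$ we mean a curve in the class of a Schubert curve. We say that $F$ has \textit{long root type} if $\Aut^\circ(F)$ acts transitively on the lines in each such class. This is always so when $\Aut^\circ(F)$ is simply laced.

\begin{Theorem}\label{thm:hom}
In the setting of Theorem~\ref{thm:main}, assume one of the following.
\begin{enumerate}
\item[(a)] In each simple factor of $\LL$, the closure of $\orb$ contains a nonzero Richardson orbit.
\item[(b)] The variety $F$ has long root type, and the restriction of $\ad \cP$ to any line has no summand of degree at least two.
\end{enumerate}
Then $F = G/P$ for a semisimple group $G$ acting transitively on $\cP/Z(L)$, and $Y_1$ is the normalization of $G \times^P (\overline{\orb} \times \mathfrak{u}_P)$. In particular, $X_1$ is a nilpotent cover.
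\end{Theorem}

The orbit $\orb$ is nonzero in every simple factor, so (a) is automatic if $L$ has type $A$.

We do not prove the singular LeBrun--Salamon conjecture in full. The results above leave two cases open. The first is that of $\Q$-factorial terminal cones. The second is the homogeneity of $\cP$ when both (a) and (b) fail. Both do fail in some homogeneous examples, such as a null correlation bundle of rank at least four coupled to the minimal orbit.

\subsection{Hamiltonian Cox spaces}

As a special case, we see that the situation of \cite{BG} and its parabolic variant account for all contact cones with a projective symplectic resolution.

\begin{Corollary}\label{cor:cox}
Suppose that $Y$ is smooth or, more generally, that $\dim F = \frac{1}{2}\dim X$. Then $Y \cong T^*(G/P)$ with $G$ simply connected, and the Hamiltonian Cox space of $X$ is the affine closure of $T^*(G/[P,P])$.
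\end{Corollary}

\section{Notation}

\subsection{Reminders on Symplectic Varieties}

A \textit{symplectic variety} \cite{Be00} is a normal variety with a symplectic form on its smooth locus which extends to a regular form on a resolution. Equivalently, it has rational Gorenstein singularities and a symplectic form on its smooth locus \cite[Theorem 6]{Na01}. By \cite[Theorem 2.3]{Ka}, it has finitely many symplectic leaves. They are the components of the strata given by the iterated singular loci, and the normalization of each leaf closure is again a symplectic variety.

\begin{Lemma}\label{lem:pullback}
Let $g \colon V \to Y$ be a morphism from a smooth variety to a symplectic variety, and let $\cL$ be the leaf containing the image of the generic point.
\begin{enumerate}
\item The pullback of the symplectic form of $\cL$ extends to a regular form on $V$.
\item Suppose $\Gm$ acts on $Y$ so that $\omega$ has weight one, that $V$ is a vector space with the scaling action, and that $g$ is equivariant with finite fibres. Then $\dim \cL \geq 2\dim V$.
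\end{enumerate}
\end{Lemma}

\begin{proof}
The form extends to a resolution of $\overline{\cL}$, and $g$ lifts to this resolution outside a subset of codimension two. This gives (1). In (2), every regular $2$-form of weight one on $V$ is zero, so $g(V) \cap \cL$ is isotropic.
\end{proof}

\subsection{Notation for Contact Cones}

A function has degree $j$ if $f(t \cdot x) = t^j f(x)$, and $E$ denotes the Euler vector field. Let $X$ be a contact cone. Its Poisson bracket has degree $-1$. The vertex is a leaf, because two positive weights cannot sum to one.

If $v$ is a symplectic vector field of degree zero, then $\iota_v\omega = d(\iota_E\iota_v\omega)$. Hence $\mathrm{Lie}\,K(X) \cong R_1$, and every closed subgroup $L \subseteq K(X)$ has an equivariant moment map $\mu \colon X \to \LL^*$ of degree one.

Let $T \subseteq K(X)$ be a torus, and let $W \supsetneq \{o\}$ be a closed reduced subset stable under $\Gm \times T$. The \textit{weight polytope} $\Pi(W)$ is the convex hull of the points $\beta/j$, where $j > 0$ and $\beta$ is a $T$-weight of $\O(W)_j$. It suffices to use the weights of a finite set of generators. We call $x \neq o$ an \textit{eigenpoint of weight} $\chi \in X^{\bullet}(T)$ if $\tau x = \chi(\tau) \cdot x$ for all $\tau \in T$. The weight of an eigenpoint of $W$ lies in $\Pi(W)$.

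\begin{Lemma}\label{lem:vertex}
Every vertex of $\Pi(W)$ is the weight of an eigenpoint of $W$.
\end{Lemma}

\begin{proof}
If $\chi$ is a vertex, then the weight spaces of $\O(W)$ with $\beta \neq j\chi$ span an ideal. The quotient is isomorphic to a subalgebra of $\O(W)$ with nonzero elements of positive degree. So it defines a subcone containing a point $x \neq o$. The orbit $\Gm \cdot x$ is $T$-stable. Since this orbit is free, $T$ acts on it through a character, and this character must be $\chi$.
\end{proof}

\subsection{Principal Bundles}

For a principal $L$-bundle $\cP \to F$ we have the Atiyah sequence $0 \to \ad\cP \to \At\cP \to T_F \to 0$. In these terms,
\begin{equation}\label{eq:ind}
\Ind(\cP, W) = (\cP \times^L W) \times_{(\ad\cP)^*} (\At\cP)^*.
\end{equation}
The Poisson bracket is given by the fibrewise bracket on $\cP \times^L W$, the Lie bracket of $\At\cP$, and the action of $\At\cP$ on $\cP \times^L W$ by vector fields. The construction is unchanged by a reduction of the structure group.

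A vector bundle on a flag variety which is trivial on every line is trivial \cite{Pa}. The same then holds for principal bundles with connected reductive structure group $L$, since $\mathrm{GL}_m/L$ is affine for any embedding $L \subseteq \mathrm{GL}_m$.

\subsection{Two Recent Theorems}

Our proofs depend on the following two results, both of which are currently preprints.

\begin{Theorem}[{\cite[Theorem 37.1]{Li}}]\label{thm:Li}
A smooth projective variety which is convex and rationally connected is a flag variety. In particular, this holds for a rationally connected projective manifold with nef tangent bundle.
\end{Theorem}

The next statement collects \cite[Theorem 1.1, Corollary 1.3]{Od} and the properties of the metric established in \cite[Sections 1 and 2]{Od}.

\begin{Theorem}[Odaka]\label{thm:Odaka}
Every germ of a symplectic variety is analytically isomorphic to the germ at the vertex of a K-polystable cone $(C, \xi)$ carrying a symplectic form $\omega_C$ of $\xi$-weight two. Given a torus $\mathbb{T} \subseteq \Aut(C)$ whose Lie algebra contains the Reeb vector $\xi$, there is a weak Calabi--Yau cone metric $g$ on $C$ with Reeb vector $\xi$ which is invariant under the compact form of $\mathbb{T}$. It is smooth on $C^{\mathrm{reg}} \setminus \{o\}$. Writing $r$ for its radius, we have:
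\begin{enumerate}
\item If $f_i$ are homogeneous generators of $\O(C)$ of $\xi$-weights $d_i$, then $r/\max_i |f_i|^{1/d_i}$ is bounded above and away from zero.
\item Every regular $2$-form of $\xi$-weight two on $C^{\mathrm{reg}}$ is parallel.
\item Each annulus $\{a < r < b\} \subseteq C^{\mathrm{reg}}$, with $0<a<b<\infty$, has finite volume. It carries smooth functions $0 \leq \chi_k \leq 1$ which vanish near the singular locus, tend pointwise to one, and satisfy $\int |\nabla\chi_k|^2 \to 0$.
\end{enumerate}
\end{Theorem}

The valuation $\mathrm{wt}_\xi$ minimizes the normalized volume \cite{LX}, and the minimizer is unique up to scaling \cite{XZ21}. It is therefore preserved by every automorphism of $C$ which fixes the vertex.

\section{Geometry of $\mathbb{P}X$}

In this section $X$ is a contact cone of dimension $2n > 0$. We prove Theorem~\ref{thm:KE} by comparing two symmetries of the weight polytope. One comes from freeness, and the other from the quaternions.

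\subsection{Symmetry of the Weight Polytope}

\begin{Proposition}\label{prop:symmetric}
For every torus $T \subseteq K(X)$ we have $\Pi(X) = -\Pi(X)$.
\end{Proposition}

\begin{proof}
A rational polytope is determined by its images under cocharacters. So we may assume that $T = \Gm$, acting through $\nu$, and that $\Pi(X) = [-b, a]$. Suppose that $a > b$. Then $a$ is positive, and by Lemma~\ref{lem:vertex} it is the weight of an eigenpoint $x$. In particular $a$ is an integer.

Let $\Gamma \subseteq T$ be the subgroup of order $a$. It fixes $x$. Let $S$ be the component through $x$ of the $\Gamma$-fixed locus in the leaf of $x$. This is a symplectic submanifold of the leaf, stable under $\Gm \times T$. By freeness, the weight of any eigenpoint of $\overline{S}$ is divisible by $a$. It is also at least $-b > -a$, so it is nonnegative. Lemma~\ref{lem:vertex} now shows that $T$ has nonnegative weights on $\O(\overline{S})$. Hence $\lim_{t \to 0}\nu(t)s$ exists for all $s \in \overline{S}$.

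The same is then true on an equivariant resolution $\widehat{S} \to \overline{S}$. At the limit of a general point of $\widehat{S}$, all tangent weights $w_i$ are nonnegative. By Lemma~\ref{lem:pullback}(1), $\widehat{S}$ carries a nonzero $T$-invariant regular form of top degree. In linearizing coordinates, every term of this form has weight at least $\sum_i w_i$. Hence all $w_i$ vanish and $T$ acts trivially on $S$. This is impossible, since $x$ has weight $a \neq 0$. So $a \leq b$, and replacing $\nu$ by its inverse gives $a = b$.
\end{proof}

\subsection{The Reeb Vector}

Let $\xi_0$ denote the cocharacter giving the grading of $X$.

\begin{Proposition}\label{prop:reeb}
In Theorem~\ref{thm:Odaka}, applied to the germ $(X,o)$, one may take $(C, \xi) = (X, 2\xi_0)$.
\end{Proposition}

We prove this after the following lemma.

\begin{Lemma}\label{lem:commute}
One may take $C = X$, with $\xi$ and $\xi_0$ in the Lie algebra of a common torus $\mathbb{T}$. Moreover, $X$ then has a symplectic form $\omega'$ of $\xi_0$-weight one and $\xi$-weight two.
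\end{Lemma}

\begin{proof}
Identify the complete local rings of $X$ and $C$ at their vertices. The automorphism group of this ring is an extension of a linear algebraic group by a pro-unipotent group, so its maximal tori are conjugate. We may therefore assume that the torus generated by $\xi$ commutes with $\Gm$. Each of the two tori preserves the weight spaces of the other, and these are finite dimensional. So the two subalgebras spanned by weight vectors coincide, that is, $\O(X) = \O(C)$.

Decompose $\omega = \sum_c \omega_c$ according to $\xi$-weight. Each $\omega_c$ is closed and has $\xi_0$-weight one, so $\omega_c = d(\iota_E\omega_c)$. Suppose that $\omega_c \neq 0$ for some $c < 2$. The vector field $v$ defined by $\iota_v\omega_C = \iota_E\omega_c$ is nonzero and has negative $\xi$-weight, so it is locally nilpotent. The automorphism $\exp(v)$ fixes $o$, since $\{o\}$ is a component of a singular stratum. It lowers $\mathrm{wt}_\xi(f)$ for any homogeneous $f$ with $v(f) \neq 0$. This contradicts the invariance of $\mathrm{wt}_\xi$, so only weights $c \geq 2$ occur.

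The forms $\omega^n$ and $\omega_C^n$ both generate the canonical module, so they are proportional. Thus $\omega^n$ has $\xi$-weight $2n$, which forces $\omega^n = \omega_2^n$. We take $\omega' = \omega_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reeb}]
Put $\nu := \xi/2 - \xi_0$. This is a real cocharacter of the subtorus of $\mathbb{T}$ preserving $\omega'$. Choose $\mathbb{T}$-homogeneous generators $f_i$ of $\O(X)$, of degrees $j_i > 0$ and $\nu$-weights $w_i$. Their $\xi$-weights are $d_i = 2(j_i + w_i) > 0$. Apply Proposition~\ref{prop:symmetric} to the contact cone $(X, \omega')$. It shows that the largest and smallest of the numbers $w_i/j_i$ are $a$ and $-a$, for some $0 \leq a < 1$. We must show that $a = 0$.

Let $g$ be the metric of Theorem~\ref{thm:Odaka} and let $I$ be the complex structure. Write $\mathrm{Re}\,\omega' = g(A\,\cdot\,, \cdot)$. The endomorphism $A$ is parallel, skew and invertible, and it anticommutes with $I$. Hence $I$, $J := A(-A^2)^{-1/2}$ and $K := IJ$ form a hyperk\"ahler structure.

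Let $\varrho = r\partial_r$, so that $\nabla\varrho = \mathrm{id}$. Let $U$ be the real vector field with flow $\nu(e^t)$, and put $V := IU$. The flow of $V$ lies in the compact torus, so it preserves $g$, $r$ and $J$. Consider the dilation invariant functions
\[
m_I := g(I\varrho, V)/r^2 = U(\log r), \qquad m_K := g(K\varrho, V)/r^2 .
\]

We first find the range of $m_I$. The function $\log r$ is plurisubharmonic and invariant under the compact torus, so $t \mapsto \log r(\nu(e^t)x)$ is convex. By Theorem~\ref{thm:Odaka}(1), it differs by a bounded amount from $\max_i\,(tw_i + \log|f_i(x)|)/d_i$. Its derivative therefore lies between the smallest and the largest of the numbers $w_i/d_i$. The derivative approaches both of them if no $f_i$ vanishes at $x$. Thus
\begin{equation}\label{eq:range}
\sup m_I = \frac{a}{2(1+a)}, \qquad \inf m_I = \frac{-a}{2(1-a)}.
\end{equation}

Next we use the familiar rotation of the hyperk\"ahler moment map. Put $\zeta := J\varrho$. Then $\nabla\zeta = J$, so $\zeta$ is divergence free. Also $|\zeta| = r$ and $\zeta(r) = 0$. Since $[V, \zeta] = 0$ we have $\nabla_\zeta V = JV$, and it follows that
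\[
\zeta(m_I) = 2m_K, \qquad \zeta(m_K) = -2m_I .
\]
We do not know that $\zeta$ is complete on $X^{\mathrm{reg}}$, so we argue with measures. Put $m := (m_I, m_K)$. Take $\phi \in C_c^\infty(\R^2)$ and a nonzero bump function $\psi(r) \geq 0$, and let $\chi_k$ be the cutoffs on an annulus containing the support of $\psi$. The divergence theorem gives
\[
\int \psi\chi_k\,\zeta(\phi \circ m) = -\int \psi\,(\phi \circ m)\,\zeta(\chi_k).
\]
The right hand side tends to zero by Theorem~\ref{thm:Odaka}(3). The function $\zeta(\phi \circ m)$ is the composite of $m$ with a nonzero multiple of the angular derivative of $\phi$, so it is bounded. Letting $k \to \infty$, we find that the finite measure $m_*(\psi\,d\mathrm{vol})$ on $\R^2$ is rotation invariant. Its support is the closure of the image of $m$. Hence $\sup m_I = -\inf m_I$, and \eqref{eq:range} gives $a = 0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:KE}}

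By Proposition~\ref{prop:reeb}, $X$ is a K-polystable Calabi--Yau cone whose Reeb vector generates the given free action. Its quotient $\mathbb{P}X$ is therefore K-polystable \cite{LWX}, and the transverse metric is a weak K\"ahler--Einstein metric. By \cite{ABHX}, $\Aut(\mathbb{P}X)$ is reductive. Hence so is the group $\mathsf{A}$ of all graded automorphisms of $X$.

Let $\Omega$ be the finite dimensional space of closed $2$-forms of weight one on $X^{\mathrm{reg}}$. For $\eta \in \Omega$ we have $\eta^n = c(\eta)\omega^n$, where $c$ is a polynomial on $\Omega$. Suppose that $c(\eta) \neq 0$ and that $\eta' \in \Omega$. The vector field $v$ defined by $\iota_v\eta = \iota_E\eta'$ has degree zero, and the Lie derivative of $\eta$ along $v$ is $\eta'$. So every $\mathsf{A}$-orbit in the irreducible affine variety $\{c \neq 0\}$ is open, and this variety is the single orbit $\mathsf{A}/K(X)$. By Matsushima's criterion, $K(X)$ is reductive. \qed

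\section{Geometry of $Y$}

From now on $\pi \colon Y \to X$ is a crepant projective partial resolution of a contact cone. Thus $Y$ is normal, $\pi$ is projective and birational, and $K_Y = \pi^*K_X$. In particular $Y$ is a symplectic variety. Put $F := \pi^{-1}(o)_{\mathrm{red}}$.

The action of $\Gm$ lifts to $Y$. Indeed, there are only finitely many crepant exceptional valuations over $X$, so each is invariant. A $\pi$-ample divisor $D$ can be chosen with $\pi_*D$ invariant, and then $\Gm$ acts on its section ring. The lifted action is free on $Y \setminus F$. Since $\pi$ is proper, $\lim_{t \to 0} t \cdot y$ exists for all $y \in Y$.

\subsection{The Fixed Locus}

\begin{Proposition}\label{prop:fixed}
The group $\Gm$ acts trivially on $F$. The variety $F$ is normal and irreducible, and $Y = \Spec_F \bigoplus_{j \geq 0}\cR_j$ with $\cR_0 = \O_F$.
\end{Proposition}

The proof needs two lemmas.

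\begin{Lemma}\label{lem:slow}
Let $W$ be a nonnegatively graded affine scheme of finite type on which $\Gm$ acts freely outside the fixed locus. Let $c \colon \A^1 \to W$ be nonconstant. If $\deg(f \circ c) \leq \kappa j$ for all $j$ and all $f \in \O(W)_j$, then $\kappa \geq 1$.
\end{Lemma}

\begin{proof}
We may take $\kappa$ minimal. It is then a positive rational number, with denominator $q$ say. Sending $f \in \O(W)_j$ to the coefficient of $u^{\kappa j}$ in $f(c(u))$ defines a point of $W$. By minimality, this point is not $\Gm$-fixed. It is fixed by the $q$-th roots of unity, so $q = 1$.
\end{proof}

\begin{Lemma}\label{lem:nonegative}
Let $U = \Spec S$ be a $\mathbb{Z}$-graded affine symplectic variety whose form has weight one. Let $U^0$ be the fixed locus, and let $U^+$ be the zero locus of $S_{<0}$. If $U^0$ is nonempty and $\Gm$ acts freely on $U^+ \setminus U^0$, then $S_{<0} = 0$.
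\end{Lemma}

\begin{proof}
Suppose not. Choose nonzero homogeneous generators $x_i$ of degrees $\geq 0$ and $y_k$ of degrees $-e_k < 0$. Put $\bar{y}_k := y_k/t^{e_k}$, and consider the extended Rees algebra $\C[x_i, \bar{y}_k, t] \subseteq S[t^{\pm 1}]$. Evaluation at a point of $U^0$ maps this algebra onto $\C[t]$, so $t$ is not a unit. Give $S_j$ bidegree $(j,0)$ and $t$ bidegree $(-1,-1)$. Then $\bar{y}_k$ has bidegree $(0, e_k)$.

Adjoin $s = t^{1/N}$ and let $S'$ be the normalization. Choose $N$ so that the divisor $\{s = 0\}$ in $\Spec S'$ is generically reduced. Each component $D$ of this divisor maps into $U^+ \times \{0\}$, so it is exceptional over $U \times \A^1_s$. The pair $(U \times \A^1, U \times \{0\})$ is purely log terminal, because $U$ has canonical singularities. Hence $\omega^{\mathrm{top}} \wedge ds/s$ has no pole along $D$. This means that the relative volume form $\omega^{\mathrm{top}}$ vanishes along $D$, so the relative Poisson bivector has a pole along $D$.

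Let $p \geq 1$ be the largest of these pole orders, and let $D$ be a component attaining it. Since $S'$ is normal, $s^p\{\cdot,\cdot\}$ is a bracket on $S'$. It is linear over $\C[s]$, so it induces a bracket on the bigraded domain $B := \O(D)$. This bracket is nonzero, and it has bidegree $(-1-\gamma, -\gamma)$ with $\gamma := p/N > 0$.

The ring $B$ is finite over the subring generated by the $x_i$ and the $\bar{y}_k$, so both gradings of $B$ are nonnegative. It follows that $\{x_i, x_{i'}\} = 0$ and $\{\bar{y}_k, \bar{y}_{k'}\} = 0$ in $B$. Since the bracket is nonzero, some $\{\bar{y}_k, x_i\}$ is nonzero.

The derivation $\partial := \{\bar{y}_k, \cdot\}$ lowers the first degree by $1 + \gamma$, so it is locally nilpotent. Take a general $z \in D$, and let $c(u)$ be the image of $\exp(u\partial)z$ in $U^+$. This curve is nonconstant, and $\deg(f \circ c) \leq j/(1+\gamma)$ for all $f \in S_j$ with $j \geq 0$. This contradicts Lemma~\ref{lem:slow}.
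\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fixed}]
Suppose that $F$ contains a nontrivial orbit. The weight of a linearized ample line bundle is strictly monotone from the $0$-end to the $\infty$-end of any such orbit. So we can choose one whose $\infty$-end $y$ has the following property: no nontrivial orbit in $F$ has its $0$-end in the connected component of $Y^{\Gm}$ through $y$.

By Sumihiro's theorem, $y$ has an invariant affine neighbourhood $U$. After inverting an invariant function, we may assume that $U^0$ lies in this connected component. Then $U^+ \setminus U^0$ does not meet $F$, so $\O(U)$ is nonnegatively graded by Lemma~\ref{lem:nonegative}. But $U$ contains a nontrivial orbit together with its limit as $t \to \infty$, which is absurd.

Hence $F = Y^{\Gm}$. Lemma~\ref{lem:nonegative} now applies to every invariant affine open set $U$ meeting $F$. Such a set consists of exactly the points whose limit lies in $U \cap F = \Spec \O(U)_0$, and these sets cover $Y$. The proposition follows.
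\end{proof}

\subsection{The Leaf Through $F$}

\begin{Proposition}\label{prop:leaf}
The variety $F$ is a flag variety. It lies in a closed leaf of $Y$, which is isomorphic to $T^*F$.
\end{Proposition}

\begin{proof}
Put $d := \dim F$; we may assume $d > 0$. Let $\cL$ be the leaf through the generic point of $F$, and let $M$ be the normalization of $\overline{\cL}$. At a general point of $F$, the tangent weights of $\cL$ are nonnegative, and $\omega$ pairs them so that they sum to one. So they are $0$ and $1$, each with multiplicity $d$. Therefore $M$ is a vector bundle of rank $d$ over a dense open subset of $F$. Since $F$ is normal, it is also the fixed locus of $M$.

The projectivization $\mathbb{P}M \to F$ has general fibre $\mathbb{P}^{d-1}$. By freeness, $\O_{\mathbb{P}M}(1)$ is a relatively ample line bundle. It is the pullback of $H$, so it is nef.

We now flatten this family, as in \cite{HN}. Let $\widehat{F} \to F$ be the normalization of the closure of the family of general fibres in the relative Chow variety. We use \cite[Proposition 4.10]{AD}: an equidimensional projective morphism of normal varieties is a projective bundle, if it has a relatively ample line bundle whose restriction to a general fibre is $(\mathbb{P}^{d-1}, \O(1))$. Apply this to the normalized universal cycle. We obtain a vector bundle $N \to \widehat{F}$ of rank $d$ and a proper birational equivariant map $\rho \colon N \to M$. The map $\rho$ is finite on each fibre $N_b$, and the image $\rho(N_b)$ determines $b$ up to finitely many choices.

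We claim that $\rho$ contracts no divisor. Such a divisor would be $N|_\Delta$ for a prime divisor $\Delta \subseteq \widehat{F}$. Over the smooth locus of $\Delta$, Lemma~\ref{lem:pullback}(1) gives a closed $2$-form $\eta$ of weight one on $N|_\Delta$. We have $\eta = d(\iota_E\eta)$, and $\iota_E\eta$ is a $1$-form of weight one killed by $E$. So $\eta$ is the pullback of the canonical symplectic form under a bundle map $N|_\Delta \to T^*\Delta$.

Suppose that this bundle map is not generically surjective. Then $\eta$ vanishes on $N|_\Gamma$ for some analytic curve germ $\Gamma$ through a general point of $\Delta$. The image of $N|_\Gamma$ has dimension $d+1$, and it is generically isotropic in a leaf of dimension at most $2d$. This is impossible, so $\eta$ has generic rank $2d-2$. If $N|_\Delta$ were contracted, its image would therefore be generically a symplectic manifold of dimension $2d-2$. The sets $\rho(N_b)$ would be isotropic in it, of dimension $d$. This is again impossible, and the claim follows.

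Thus $N$ is a symplectic variety. If $b$ were a singular point of $\widehat{F}$, then $N_b$ would lie in the singular locus of $N$, contradicting Lemma~\ref{lem:pullback}(2). So $\widehat{F}$ is smooth. As above, the symplectic form of $N$ comes from a bundle map $N \to T^*\widehat{F}$, which must now be an isomorphism. Since $\O_{\mathbb{P}M}(1)$ is nef, $T_{\widehat{F}}$ is nef. Every effective divisor on $\widehat{F}$ is then nef \cite[Corollary 1.5]{De}, so every big divisor is ample. Hence the birational map $\widehat{F} \to F$ is an isomorphism, and $M \cong T^*F$.

The Hamiltonian vector field of a local section of $\O_F$ has degree $-1$, so it is locally nilpotent. Its flow preserves the leaves of $Y$ and acts on $T^*F$ by translations along the fibres. Therefore each fibre $T_y^*F$ maps into a single leaf. By Lemma~\ref{lem:pullback}(2) this leaf has dimension at least $2d$, so it is $\cL$. Hence $\cL$ is closed, and being smooth it equals $M$.

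Finally, the Fano variety $\mathbb{P}X$ is rationally connected \cite{Zh} and rationally dominates $F$. So $F$ is rationally connected, and it is a flag variety by Theorem~\ref{thm:Li}.
\end{proof}

\subsection{The Transverse Cone}

\begin{Proposition}\label{prop:coupling}
There are a contact cone $X'$ and a principal $K(X')$-bundle $\cP \to F$ such that $Y \cong \Ind(\cP, X')$ as graded Poisson varieties.
\end{Proposition}

\begin{proof}
Let $\cR' \subseteq \cR$ be the Poisson centralizer of $\O_F$. By Proposition~\ref{prop:leaf}, the map $\cR_1 \to T_F$ given by the bracket is surjective. So we can locally choose \'etale coordinates $q_i$ on $F$ and sections $p_i \in \cR_1$ with $\{p_i, q_j\} = \delta_{ij}$. The derivations $\{\cdot, q_j\}$ commute and are locally nilpotent. Taylor expansion in the $p_i$ then gives
\begin{equation}\label{eq:slice}
\cR = \cR'[p_1, \dots, p_d],
\end{equation}
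a polynomial ring over $\cR'$. In particular, $\cR'$ is a finitely generated graded Poisson $\O_F$-algebra.

By the Jacobi identity, each $\{p_i, \cdot\}$ is a graded Poisson derivation of $\cR'$ lifting $\partial/\partial q_i$. These derivations give a connection on each coherent sheaf $\cR'_j$, which is therefore locally free. Parallel transport along the coordinate directions, taken one after another, trivializes the graded Poisson algebra $\cR'$ analytically locally on $F$. Let $X'$ be the spectrum of a fibre. Let $\cP$ be the scheme of graded Poisson isomorphisms between $X'$ and the fibres. It is a principal $K(X')$-bundle.

By \eqref{eq:slice}, $X'$ is normal with rational Gorenstein singularities, and $\Gm$ acts freely outside its vertex. The $q_i$ commute with each other and with $\cR'$. So the Pfaffian of the bracket of $Y$ equals, up to sign, that of the bracket of $X'$. Hence $X'$ is symplectic on its smooth locus, and it is a contact cone.

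The action of $\cR_1$ on $\cR'$ defines an $\O_F$-linear map of Lie algebroids $\cR_1 \to \At\cP$. It restricts to the isomorphism $\cR'_1 \cong \ad\cP$ and induces the identity on $T_F$, so it is an isomorphism. Now \eqref{eq:slice} reads $\cR = \cR' \otimes_{\Sym\ad\cP}\Sym\At\cP$, which is \eqref{eq:ind}. The brackets agree by construction.
\end{proof}

\section{Proof of Main Theorem}

\subsection{The Structure Group}

The flag variety $F$ is simply connected, and $K(X')$ is reductive by Theorem~\ref{thm:KE}. So the bundle of Proposition~\ref{prop:coupling} has a reduction to a connected reductive subgroup $L \subseteq K(X')$. Choose $L$ of minimal dimension, and from now on let $\cP$ denote the reduced bundle. Let $\mu \colon X' \to \LL^*$ be the moment map, $T \subseteq L$ a maximal torus and $W_L$ the Weyl group.

On a line $C \subseteq F$, Grothendieck's theorem gives a reduction of $\cP$ to $T$. Its \textit{splitting type} is the cocharacter $\nu$ such that a character $\chi$ induces the line bundle $\O(\langle\chi,\nu\rangle)$. The splitting types on $C$ form a $W_L$-orbit.

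\begin{Proposition}\label{prop:group}
The group $L$ is semisimple, and the splitting types on lines span $\mathrm{Lie}\,T$. Moreover, $L$ acts trivially on the set $\mu^{-1}(0)$.
\end{Proposition}

We deduce this from the following lemma.

\begin{Lemma}\label{lem:sign}
If $x \in \mu^{-1}(0)$ is an eigenpoint of weight $\chi$, then $\langle\chi,\nu\rangle \leq 0$ for every splitting type $\nu$.
\end{Lemma}

\begin{proof}
The map $\A^1 \to X'$, $t \mapsto t \cdot x$, induces a map from the total space of $\O_C(\langle\chi,\nu\rangle)$ to $\cP \times^L X'$. Since $\mu(x) = 0$, we can lift it to $Y$ using the zero section of $(\At\cP)^*$ in \eqref{eq:ind}. The composite to the affine variety $X$ is $\Gm$-equivariant, and it sends nonzero vectors to $X \setminus \{o\}$. The total space of a line bundle of positive degree has no nonconstant functions, so the degree is at most zero.
\end{proof}

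\begin{proof}[Proof of Proposition~\ref{prop:group}]
We may assume that $X'$ is not a point. Let $\nu$ be a splitting type. Its average $\bar{\nu}$ over $W_L$ is its central component. Let $\chi$ be a vertex of $\Pi(X')$, and choose an eigenpoint $x$ of weight $\chi$. If $\mu(x) = 0$, then $\langle\chi,\bar{\nu}\rangle \leq 0$ by Lemma~\ref{lem:sign}. Otherwise $\chi$ is a weight of $\LL^*$, and $\langle\chi,\bar{\nu}\rangle = 0$. So $\bar{\nu}$ is nonpositive on $\Pi(X')$, and by Proposition~\ref{prop:symmetric} it vanishes there. Since $T$ acts faithfully, $\bar{\nu} = 0$.

Let $L_1 \subseteq L$ be the product of those simple factors in which some splitting type has a nonzero component. The bundle $\cP/L_1$ is trivial on all lines, so it is trivial. Thus $\cP$ reduces to $L_1$, and $L = L_1$ by minimality. The span of the splitting types is $W_L$-stable and has a nonzero component in every simple factor. It is therefore all of $\mathrm{Lie}\,T$.

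Finally, let $x \in \mu^{-1}(0)$ be an eigenpoint of weight $\chi$. The numbers $\langle\chi, w\nu\rangle$, for $w \in W_L$, are nonpositive and sum to zero. So they all vanish, for every $\nu$, and $\chi = 0$. By Lemma~\ref{lem:vertex}, $T$ acts trivially on $\mu^{-1}(0)$. Hence so does $L$.
\end{proof}

\subsection{Splitting the Transverse Cone}

\begin{Proposition}\label{prop:split}
The image of $\mu$ is the closure of a nilpotent orbit $\orb$, which is nonzero in every simple factor. The quotient $X_0 := X' \git L$ is a contact cone. The natural map $X' \to \widetilde{\orb} \times X_0$ is finite, surjective, quasi-\'etale and Poisson.
\end{Proposition}

\begin{proof}
The map $\Phi \colon X' \to \LL^* \times X_0$ is graded. It is Poisson, because invariant functions commute with $\LL$. A point over the origin lies in the null cone, and it is $L$-fixed by Proposition~\ref{prop:group}. So it is the vertex, and $\Phi$ is finite.

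The orbit of $x$ under the stabilizer of $\mu(x)$ lies in a fibre of $\Phi$. Hence $\LL_x = \LL_{\mu(x)}$. At a smooth point, the image of $d\mu$ is $\LL_x^\perp$, and this is now the tangent space to the orbit of $\mu(x)$. So the cone $\overline{\mu(X')}$ has a dense orbit $\orb$, which must be nilpotent. It is nonzero in every simple factor because $L$ acts faithfully.

A general $L$-orbit in $X'$ has dimension $\dim\orb$, so $\dim X_0 + \dim\orb \leq \dim X'$. The finite map $X' \to \overline{\orb} \times X_0$ is therefore surjective, and it factors through $\widetilde{\orb} \times X_0$.

Near a general point of a ramification divisor, the latter map would have the form $(z, z') \mapsto (z^e, z')$ with $e > 1$. The Poisson bivector of $X'$ would then be invariant under a complex reflection, contradicting nondegeneracy. So the map is quasi-\'etale, and the bracket of $X_0$ is nondegenerate on its smooth locus. In particular $X_0$ has trivial canonical class. It has rational singularities by \cite{Bo}, so it is a symplectic variety.

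By surjectivity, $\mu^{-1}(0)$ maps onto $X_0$. This map is also injective, since invariants separate fixed points. Hence $\Gm$ acts freely on $X_0$ outside the vertex.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Part (1) follows from Propositions~\ref{prop:leaf}, \ref{prop:coupling} and \ref{prop:group}. Part (2) is contained in Proposition~\ref{prop:split}.

For (3), apply $\Ind(\cP, -)$ to the map of Proposition~\ref{prop:split}. Since $L$ acts trivially on $X_0$, this gives the required map $Y \to Y_1 \times X_0$. Its target is normal, so $\O(X) = \O(Y)$ is integral over $\O(Y_1) \otimes \O(X_0)$. By the Artin--Tate lemma, this subring is finitely generated. Hence so is $\O(Y_1)$, and $X \to X_1 \times X_0$ is finite and surjective.

It follows that $Y_1 \to X_1$ is proper and generically finite. Being the affinization map, it is birational. The variety $Y_1$ is quasiprojective, and it is symplectic because $\widetilde{\orb}$ is. So $Y_1 \to X_1$ is a crepant projective partial resolution. Finally, $X \to X_1 \times X_0$ is quasi-\'etale by the argument with complex reflections used above. \qed

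\begin{proof}[Proof of Corollary~\ref{cor:decomp}]
Suppose that $X$ is not $\Q$-factorial terminal, and let $Y$ be a $\Q$-factorial terminalization \cite{BCHM}. Then $Y$ is not affine, so $\dim F > 0$ by Proposition~\ref{prop:fixed}. Hence $\dim X_0 < \dim X$, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cox}]
If $Y$ is smooth then so is $X'$, and a smooth contact cone is a point. In general $\dim X = 2\dim F + \dim X'$. So in both cases $Y \cong T^*(G/P)$. Its universal graded Poisson deformation is the quotient of $T^*(G/[P,P])$ by the free action of the torus $P/[P,P]$. Since $G$ is simply connected, the characters of this torus give all line bundles on the quotient, each exactly once. The Cox ring is therefore $\O(T^*(G/[P,P]))$.
\end{proof}

\section{Proof of Theorem~\ref{thm:hom}}

Write $L_{\mathrm{ad}} := L/Z(L) = \prod_i L_i$ as a product of simple groups, and let $\cP_{\mathrm{ad}}$ and $\cP_i$ be the associated bundles. By Proposition~\ref{prop:group}, each $\cP_i$ is nontrivial on some line. We identify $\LL$ with $\LL^*$, and regard $\Ind(\cP, \overline{\orb})$ as a closed subvariety of $(\At\cP)^*$.

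\subsection{Preliminary Reductions}

\begin{Lemma}\label{lem:nef}
Let $C \to F$ be a morphism from a smooth projective curve. A line subbundle of the pullback of $(\At\cP)^*$ which maps into $\Ind(\cP, \overline{\orb})$ has degree at most zero.
\end{Lemma}

\begin{proof}
The fibre of $Y \to X_0$ over the vertex maps finitely and equivariantly onto $\Ind(\cP, \overline{\orb})$. On the projectivization of this fibre, the tautological bundle $\O(1)$ is the pullback of $H$. So $\O(1)$ is nef on the projectivization of $\Ind(\cP, \overline{\orb})$.
\end{proof}

\begin{Lemma}\label{lem:enough}
Suppose that $F = G/P$ with $G$ semisimple, and that $\cP_{\mathrm{ad}} \cong G \times^P L_{\mathrm{ad}}$ for a homomorphism $P \to L_{\mathrm{ad}}$ with semisimple image. Then the conclusion of Theorem~\ref{thm:hom} holds.
\end{Lemma}

\begin{proof}
By the minimality of $L$, the homomorphism is surjective. So $G$ is transitive on $\cP_{\mathrm{ad}}$, and $\LL$ is identified with an ideal in a Levi subalgebra of $\mathfrak{p}$. Then $(\At\cP)^* = G \times^P (\LL \oplus \mathfrak{u}_P)$ and $\Ind(\cP, \overline{\orb}) = G \times^P (\overline{\orb} \times \mathfrak{u}_P)$. The moment map of the latter variety is proper, and its image is a nilpotent orbit closure. Hence $X_1$ is finite over this closure. In particular, $\Gm$ acts freely on $X_1$ outside the vertex.
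\end{proof}

\subsection{The Case (a)}

By hypothesis there is a parabolic subgroup $Q \subseteq L$, containing no simple factor, such that $\mathfrak{q}^\perp \subseteq \overline{\orb}$. The cotangent bundle of $\cP/Q$ then maps into $\Ind(\cP, \overline{\orb})$. By Lemma~\ref{lem:nef}, $\cP/Q$ has nef tangent bundle. It is rationally connected, so by Theorem~\ref{thm:Li} it is homogeneous under a semisimple group $G$. The action descends to $F$ by Blanchard's lemma, and we write $F = G/P$.

Put $L' := \Aut^\circ(L/Q) \supseteq L_{\mathrm{ad}}$. The group $G$ acts on $\cP' := \cP \times^L L'$, which is a component of the frame bundle of $\cP/Q \to F$. So $\cP' \cong G \times^P L'$. The image $\overline{P}$ of $P$ in $L'$ acts faithfully and transitively on $L/Q$, so it is semisimple.

The connected automorphism group of a flag variety of a simple group is again simple \cite{Dm}. Hence the simple factors of $L'$, of $L_{\mathrm{ad}}$ and of $\overline{P}$ correspond to each other. It follows that the bundle attached to any simple factor of $\overline{P}$ is nontrivial on some line.

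It remains to show that the reduction $\cP_{\mathrm{ad}} \subseteq \cP'$ is $G$-stable. Since $L_{\mathrm{ad}}$ is reductive, it is the stabilizer of a vector in some representation $V$ of $L'$. The reduction is then given by a section of $G \times^P V$. Let $V_0$ be an irreducible $\overline{P}$-summand of $V$ such that $G \times^P V_0$ has a nonzero section. By irreducibility this bundle is globally generated. It has trivial determinant, so it is trivial. By the previous paragraph, $V_0$ is then the trivial representation. So every section of $G \times^P V$ is $G$-invariant, and Lemma~\ref{lem:enough} applies. \qed

\subsection{The Case (b)}

Let $G$ be the simply connected cover of $\Aut^\circ(F)$, and write $F = G/P$. Fix $i$, and choose a class of lines on some member of which $\cP_i$ is nontrivial. Let $\cU \to F$ be the universal family of lines in this class. By hypothesis, $\cU$ is $G$-homogeneous.

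The dominant splitting type of $\cP_i$ on each line is zero or minuscule. It is therefore determined by the topological type, so it is a fixed minuscule coweight $\nu$ throughout the family. Let $Q \subseteq L_i$ be the parabolic subgroup defined by $\nu$, with nilradical $\LN$. The Harder--Narasimhan reductions on the lines give a morphism $\sigma \colon \cU \to \cP_i/Q$ over $F$. The vertical cotangent bundle of $\cP_i/Q$ pulls back to $\LN \otimes \O(1)$ on each line.

Let $\orb_{\min} \subseteq \LL_i$ be the minimal orbit, and let $\theta$ be the highest root. Let $\Lambda \subseteq \LN$ be the closure of the $Q$-orbit of a highest root vector. This orbit is isotropic in $\orb_{\min}$. It is in fact Lagrangian. Indeed, the roots $\alpha$ with $\langle\alpha,\theta^\vee\rangle = 1$ come in pairs $\{\alpha, \theta - \alpha\}$, and exactly one root of each pair occurs in $\LN$.

Let $\Sigma \subseteq \sigma^*T^*(\cP_i/Q)$ be the variety of covectors whose vertical part lies in $\Lambda$. It comes with maps
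\[
T^*\cU \longleftarrow \Sigma \longrightarrow Y_{\min} := \Ind(\cP_i, \overline{\orb}_{\min}) \subseteq \Ind(\cP, \overline{\orb}),
\]
of which the second is proper.

\begin{Lemma}\label{lem:cover}
The map $\Sigma \to Y_{\min}$ is surjective.
\end{Lemma}

\begin{proof}
Fix $x \in F$ and $u \in \cU_x$, lying on the line $C$. Let $\tau \subseteq \LL_i/\mathfrak{q} = \LN^*$ be the image of $T_u\cU_x$ under $d\sigma$.

We claim that $\tau^\perp \cap \Lambda = \{0\}$. The bundle $T_{\cU/F}|_C$ is the kernel of the surjective evaluation map $H^0(N_{C/F}) \otimes \O_C \to N_{C/F}$. So it is a sum of copies of $\O(-1)$. Suppose that $0 \neq s \in \tau^\perp \cap \Lambda$. The map $s \otimes \O(1) \to \Omega_{\cU/F}|_C$ vanishes at $u$, so it vanishes identically. Now $\sigma^*\Omega_{\cP_i/Q} \to \Omega_{\cU}$ is the identity on the pullback of $\Omega_F$. Its kernel therefore maps isomorphically onto the kernel of the map on vertical parts. So $s \otimes \O(1)$ lifts to a line subbundle of $(\At\cP)^*|_C$ lying in $Y_{\min}$. This contradicts Lemma~\ref{lem:nef} and proves the claim.

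The projection $\Lambda \to \tau^*$ is thus finite, and $T_s\Lambda \cap \tau^\perp = 0$ for general $s \in \Lambda$. Consider the map to $\overline{\orb}_{\min}$ from the family of cones $\Lambda$ over $\cU_x$. The image of its differential at $(u,s)$ is $T_s\Lambda + [\tau, s]$. Since $\Lambda$ is Lagrangian, the symplectic orthogonal of this subspace is $T_s\Lambda \cap \tau^\perp = 0$. So the map is dominant and, being proper, surjective.
\end{proof}

An element $a \in \LG$ gives a vector field on $\cU$, and hence a function of degree one on $\Sigma$. This function descends to the Stein factorization of $\Sigma \to Y_{\min}$. The Stein factorization is finite and surjective over the normal variety $Y_{\min}$. Taking the trace and dividing by the degree, we obtain a function $\tilde{a}$ of degree one on $Y_{\min}$, that is, a section of $\At\cP_i$.

The value of $\tilde{a}$ at a point is a weighted average of the values of the original function on the fibre. Over a point of $T^*F \subseteq Y_{\min}$, all of these values equal the value of $a$ at that point. Hence $\tilde{a}$ lifts $a$, and $H^0(F, \At\cP_i) \to \LG$ is surjective. By Levi's theorem, the action of $G$ lifts to $\cP_i$. So $\cP_i$ comes from a homomorphism $P \to L_i$.

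The map $\sigma$ is $G$-equivariant, since Harder--Narasimhan reductions are canonical. Let $x$ be the base point of $G/P$. The radical of $P$ acts trivially on the projective homogeneous space $\cU_x$. Its image in $L_i$ therefore lies in each of the parabolic subgroups $\sigma(u)$, for $u \in \cU_x$. So the Lie algebra of this image is orthogonal to all of their nilradicals. By Lemma~\ref{lem:cover} these nilradicals span $\LL_i$, so the radical of $P$ has trivial image.

This holds for every $i$. The resulting homomorphism $P \to L_{\mathrm{ad}}$ thus has semisimple image, and Lemma~\ref{lem:enough} completes the proof. \qed

\end{document}
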